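\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}
\def\<{\langle}
\def\>{\rangle}
\def\eps{\varepsilon}
\def\E{{\mathbb E}}
\newcommand\bR{\mathbb{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cI{\mathcal{I}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{\bf An $L_p$-theory of nonlinear and degenerate stochastic parabolic
equations driven by L\'evy noise}
\author{Claude}
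\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove stochastic maximal $L_p$-regularity, $2<p<\infty$, for nonlinear and
possibly degenerate operators of gradient type, local or nonlocal, with Wiener
and jump noise. The coefficients are only measurable, the open set is arbitrary,
and the constant does not depend on the dimension. As an application, the
gradient of the solution of the stochastic $q$-Laplace equation, $q>2$, with
multiplicative Wiener noise is H\"older continuous in space and time.
\end{abstract}

\section{Introduction}

Fix an integer $d\ge1$, an open set $\cO\subset\bR^d$, and numbers
$\alpha\in(0,2]$, $q\in[2,\infty)$ and $p\in(2,\infty)$. The subject of this
paper is the $L_p$-regularity of the equation
\begin{equation}\label{spde}
du=\big(-a(\omega,t)Au+f\big)\,dt+\sum_{k=1}^\infty h^k\,dW^k_t
+\int_U g(z)\,\widetilde N(dt,dz),\qquad u(0)=u_0,
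\end{equation}
in $\cO$, with $u=0$ outside $\cO$. The $W^k$ are independent Wiener processes,
$\widetilde N$ is a compensated Poisson random measure, and $A$ is the
derivative of a convex energy of order $\alpha/2$ and growth $q$. Besides the
fractional Laplacian $\Delta^{\alpha/2}u$, possible choices of $-Au$ are
\begin{gather}
{\rm p.v.}\int_{\bR^d}\frac{G(x,y,u(y)-u(x))}{|x-y|^{d+\alpha}}\,dy,
\qquad \delta\le\partial_sG(x,y,s)\le\delta^{-1},\label{ex1}\\
{\rm p.v.}\int_{\bR^d}\frac{|u(y)-u(x)|^{q-2}(u(y)-u(x))}{|x-y|^{d+\alpha q/2}}\,dy,
\qquad \Delta_qu:=\Div(|\nabla u|^{q-2}\nabla u),\label{ex2}
\end{gather}
where $G$ is merely measurable in $(x,y)$ (see Example \ref{example}).

For linear second-order equations driven by Wiener processes, the $L_p$-theory
is due to Krylov \cite{Kr}. Kim and Kim \cite{KK} developed it for the operator
$a(\omega,t)\Delta^{\alpha/2}$ with L\'evy noise and lower-order nonlinearities.
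Mikulevi\v cius and Pragarauskas \cite{MP} obtained the sharp Besov condition on
the jump coefficient. Van Neerven, Veraar and Weis \cite{NVW} proved stochastic
maximal regularity for linear operators with a bounded $H^\infty$-calculus. All
these results rest on linear harmonic analysis. They reach quasilinear equations
by linearization (see \cite{AV}), which requires the linearized operator to have
maximal regularity itself. This is not available for \eqref{ex1} and
\eqref{ex2}, whose linearizations are rough or degenerate.

For nonlinear operators of gradient type there is an $L_2$-theory. Br\'ezis
\cite{Bz} proved $Au\in L_2$ for deterministic equations, and Gess \cite{Ge}
extended this to equations driven by Wiener processes. For stochastic systems of
$q$-Laplace type, Breit \cite{Br} obtained second-order $L_2$-estimates and,
under Uhlenbeck structure, integrability of every power of $\nabla u$. We know
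of no estimate of $Au$ in $L_p$, $p>2$, for stochastic equations with the
operators \eqref{ex1} and \eqref{ex2}. Nor do we know of a version for
multiplicative noise of the theorem of DiBenedetto and Friedman \cite{DF} on the
H\"older continuity of $\nabla u$.

Both are proved here. Theorem \ref{main} bounds $Au$ in $L_p$ for every $p>2$.
For instance, if $A=-\Delta_q$ and $u_0=g=0$, it reads
\[
\E\int_0^T\|\Delta_qu\|_p^p\,dt\le c\,\E\int_0^T\Big(\|f\|_p^p
+\big\||\nabla u|^{q/2-1}|\nabla h|_{\ell_2}\big\|_p^p\Big)dt,
\]
with $c$ independent of $d$, $\cO$ and $T$. For \eqref{ex1}, the condition on
$h$ is the one that \cite{KK} imposes for $\Delta^{\alpha/2}$ on $\bR^d$, namely
$h\in H^{\alpha/2}_p(\ell_2)$ (Theorem \ref{quadratic}). The H\"older continuity
of the gradient is Theorem \ref{holder}.

The proof is an It\^o formula for a functional $\Phi_r(u|0)$ that measures the
distance in energy from $u$ to the set $\{v:|Av|\le r\}$. The nearest point of
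this set solves an obstacle problem. The idea of using an obstacle problem in
place of the Calder\'on--Zygmund decomposition comes from the work of Ouyang,
Spector and Stockdale \cite{OSS} on Riesz transforms. Lemma \ref{first} is a
nonlinear form of their decomposition, proved by the $L_1$-accretivity argument
familiar from \cite{BC}. The new point, which makes the noise tractable, is
Lemma \ref{second}: the It\^o correction of $\Phi_r$ is bounded by that of the
energy, \emph{restricted to a set whose measure is controlled by the tail of
$Au$}. The conclusion follows by an iteration over levels, as in \cite{CP}.

Section \ref{s2} contains the estimates for the obstacle problem. In Section
\ref{s3} we construct the solution and prove the main theorem. Section \ref{s4}
gives the applications.

Throughout, $c$ denotes a constant depending only on $p$, $q$ and the
ellipticity constant $\delta$, and $X\approx Y$ means $c^{-1}X\le Y\le cX$.
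Constants $C$ may depend on other fixed quantities. We put $q':=q/(q-1)$ and
$s_+:=s\vee0$. All functions are real, functions on $\cO$ are extended by zero,
and $(\cdot,\cdot)$ is the inner product of $L_2=L_2(\cO)$. A repeated index $k$
is summed.

\section{The nonlinear fractional Laplacian and an obstacle problem}\label{s2}

We treat local and nonlocal operators together. If $\alpha=2$, let
$\Sigma:=\bR^d$, $\mu(dx):=dx$ and $Du:=\nabla u$, and let $V$ be the closure of
$C_0^\infty(\cO)$ in the norm $\|u\|_2+\|Du\|_q$. If $\alpha<2$, let
\[
\Sigma:=\{(x,y)\in\bR^{2d}:x\ne y\},\qquad
\mu(dx,dy):=\frac{dx\,dy}{|x-y|^d},\qquad
Du(x,y):=\frac{u(x)-u(y)}{|x-y|^{\alpha/2}},
\]
and let $V$ consist of all $u\in L_2$ for which that norm is finite. Norms of
functions on $\Sigma$ are taken with respect to $\mu$. The other $L_s$-norms are
taken over $\cO$.

Let $S\subset\cO$ and let $k\ge0$ be a function on $\Sigma$. If $\alpha=2$, put
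$\widehat S:=S$ and $\Pi k:=k$. If $\alpha<2$, put
\[
\widehat S:=\{(x,y):x\in S\text{ or }y\in S\},\qquad
\Pi k(x):=\int_{\bR^d}\frac{k(x,y)+k(y,x)}{|x-y|^d}\,dy .
\]
In both cases $\int_{\widehat S}k\,d\mu\le\int_S\Pi k\,dx\le2\int_\Sigma k\,d\mu$.
We use the following standard facts.
\begin{itemize}
\item[(V1)] $V$ is separable, reflexive and dense in $L_2$, and $V\cap L_1$ is
dense in $V$. The Gagliardo--Nirenberg inequality
$\|v\|_2\le C(\|v\|_1+\|Dv\|_q)$ holds on $V$.
\item[(V2)] If $v\in V$, then $v^\flat:=(v\wedge1)\vee(-1)\in V$ and
$Dv^\flat=\kappa Dv$ for a function $0\le\kappa\le1$.
\item[(V3)] If $v\in V$ vanishes outside $S$, then $Dv=0$ $\mu$-a.e.\ outside
$\widehat S$.
\item[(V4)] If $\Theta\in C_0^\infty(\Sigma)$, then
$|\int\Theta\cdot Dv\,d\mu|\le C(\Theta)\|v\|_2$ for $v\in V$.
\end{itemize}

\begin{assumption}\label{assF}
The function $F(e,\xi)$ is measurable in $e\in\Sigma$ and $C^2$ in $\xi$, where
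$\xi\in\bR^d$ if $\alpha=2$ and $\xi\in\bR$ otherwise. Both $F$ and $F_\xi$
vanish at $\xi=0$. For some $\delta\in(0,1]$ and some nonnegative
$w\in L_{q/(q-2)}(\Sigma)$,
\[
\delta\rho(\xi)I\le F_{\xi\xi}(e,\xi)\le\delta^{-1}\rho(\xi)I,
\qquad \rho(\xi):=w(e)+|\xi|^{q-2}.
\]
\end{assumption}

This assumption is in force throughout. The main case is $w=0$, and
$|\xi|^0:=1$. We suppress the variable $e$. For $u,v\in V$ define
\[
\varphi(u):=\int F(Du)\,d\mu,\qquad
\<Au,v\>:=\int F_\xi(Du)\cdot Dv\,d\mu,\qquad
\cD:=\{u\in V:Au\in L_2\}.
\]
Extended by $+\infty$, the function $\varphi$ is convex and lower semicontinuous
on $L_2$. Its subdifferential is $A$ with domain $\cD$.

\begin{example}\label{example}\rm
Multiples of $|\xi|^q$ give $\Delta^{\alpha/2}$ when $q=2$, and the operators
\eqref{ex2} in general. If $G(x,y,0)=0$ and $G(y,x,-s)=-G(x,y,s)$, then
\eqref{ex1} corresponds to $q=2$ and
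\[
F(x,y,\xi)=\tfrac12|x-y|^{-\alpha}\int_0^{-|x-y|^{\alpha/2}\xi}G(x,y,s)\,ds .
\]
In each case $F$ may be multiplied by a measurable function on $\Sigma$ that
lies between two positive constants.
\end{example}

Put $b(\xi,\eta):=F(\xi)-F(\eta)-F_\xi(\eta)\cdot(\xi-\eta)$ and
\[
B(y,u):=\int b(Dy,Du)\,d\mu=\varphi(y)-\varphi(u)-\<Au,y-u\>.
\]
Taylor's formula gives
\begin{gather}
b(\xi,\eta)\approx(F_\xi(\xi)-F_\xi(\eta))\cdot(\xi-\eta)
\approx\rho(\eta)|\xi-\eta|^2+|\xi-\eta|^q,\label{b1}\\
|F_\xi(\xi)-F_\xi(\eta)|\le c\rho(\eta)|\xi-\eta|+c|\xi-\eta|^{q-1}.\label{b2}
\end{gather}
The quantities in \eqref{b1} are also comparable to
$w|\xi-\eta|^2+\big||\xi|^{q/2-1}\xi-|\eta|^{q/2-1}\eta\big|^2$. Therefore
\begin{equation}\label{tri}
b(\xi,\eta)\approx b(\eta,\xi),\qquad
b(\xi,\eta)\le c\,b(\xi,\zeta)+c\,b(\zeta,\eta).
\end{equation}
Directly from the definition,
\begin{equation}\label{three}
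B(y,u)=B(y,v)+B(v,u)+\<Av-Au,y-v\>.
\end{equation}

\begin{defn}
For $u\in V$ and $r>0$, let $\cC_r(u)$ be the set of $v\in V$ with
$|Av-Au|\le r$, in the sense that $|\<Av-Au,\chi\>|\le r\|\chi\|_1$ for all
$\chi\in V\cap L_1$. For $y\in V$ put
\[
\Phi_r(y|u):=\inf_{v\in\cC_r(u)}B(y,v),\qquad
[y|u]_p^p:=\int_0^\infty r^{p-3}\Phi_r(y|u)\,dr .
\]
\end{defn}

The quantity $[y|u]_p$ takes the place of the $B^{\alpha-\alpha/p}_{p,p}$-norm of
$y-u$ in the linear theory (see Lemma \ref{relax}). Since $u\in\cC_r(u)$, and by
\eqref{tri},
\begin{equation}\label{quasi}
0\le\Phi_r(y|u)\le B(y,u),\qquad
\Phi_r(y_1|u)\le c\,\Phi_r(y|u)+c\,B(y_1,y).
\end{equation}

\begin{lemma}\label{proj}
Let $u,y\in V$ and $r>0$.

(i) The function $v\mapsto B(v,u)+r\|y-v\|_1$ has a unique minimizer
$v=:P_r(y|u)$ in $V$. It belongs to $\cC_r(u)$ and satisfies
$\<Av-Au,y-v\>=r\|y-v\|_1$. Moreover,
\begin{equation}\label{dual}
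\Phi_r(y|u)=B(y,v)=\max_{\chi\in V}\big\{B(y,u)-B(y-\chi,u)-r\|\chi\|_1\big\}.
\end{equation}

(ii) If $y_1\in V$ and $v_1=P_r(y_1|u)$, then
\begin{equation}\label{taylor}
\Phi_r(y_1|u)-\Phi_r(y|u)-\<Ay-Av,y_1-y\>\le B(y_1,y)-B(v_1,v).
\end{equation}
\end{lemma}

\pf The function in (i) is strictly convex, lower semicontinuous and finite at
$y$. It is coercive by (V1) and \eqref{b1}. So it has a unique minimizer $v$.
Variations in directions $\chi\in V\cap L_1$ give $v\in\cC_r(u)$. Variations in
the directions $\pm(y-v)$ give $\<Av-Au,y-v\>=r\|y-v\|_1$.

It follows that $\<Av-A\bar v,y-v\>\ge0$ for every $\bar v\in\cC_r(u)$. By
\eqref{three} we obtain the usual inequality for Bregman projections,
\begin{equation}\label{pyth}
B(y,v)+B(v,\bar v)\le B(y,\bar v),\qquad\bar v\in\cC_r(u).
\end{equation}
This is the first equality in \eqref{dual}. The maximum in \eqref{dual} is
attained at $\chi=y-v$, so the second equality is \eqref{three}.

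For (ii), apply \eqref{pyth} to $y_1$ with $\bar v=v$, and then use
\eqref{three}:
\[
B(y_1,v_1)+B(v_1,v)\le B(y_1,v)=B(y_1,y)+B(y,v)+\<Ay-Av,y_1-y\>.
\]
\qed

\begin{remark}\label{cont}\rm
Fix a continuous, strictly positive $w_1\in L_{q/(q-2)}(\Sigma)$ and put
$F_n:=F+w_1|\xi|^2/(2n)$. Then $F_n$ satisfies Assumption \ref{assF} with the
same $\delta$ and with $w+w_1/n$ in place of $w$. Objects built from $F_n$ carry
an index $n$.

If $Dy_n\to Dy$ and $Du_n\to Du$ in $L_q$, then
$\Phi^n_r(y_n|u_n)\to\Phi_r(y|u)$. Indeed, the maximizer in \eqref{dual}
satisfies $B(y-\chi,u)\le B(y,u)$. So all the maxima can be restricted to one
set $\{\|D\chi\|_q\le C\}$, on which the terms involving $B$ converge uniformly
by \eqref{b2}. The same argument shows that $\Phi_r$ is continuous on
$V\times V$. Hence $P_r$ has a closed graph and is a Borel map.
\end{remark}

For $Z\in L_2$ write $\psi_r(Z):=\int(|Z|-r)_+^2\,dx$. The next lemma estimates
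the linear term in \eqref{taylor}.

\begin{lemma}\label{first}
Let $u,y\in\cD$, $Z:=Ay-Au$, $v:=P_r(y|u)$ and $S:=\{y\ne v\}$. Then $v\in\cD$,
and $Y:=Ay-Av$ satisfies
\[
\psi_r(Z)\le\|Y\|_2^2\le(Y,Z),\qquad
(Y,Z)+r\|Y\|_1+r^2|S|\le c\,\psi_{r/2}(Z).
\]
\end{lemma}

\pf Put $e:=y-v\in V\cap L_1$. By Lemma \ref{proj}, the functional $Av-Au$ is
represented on $V\cap L_1$ by a function $\zeta$ with $|\zeta|\le r$, and
$\zeta=r\sgn e$ on $S$. For now define $Y:=Z-\zeta$.

Take $\chi\in C_0^\infty(\cO)$ with $|\chi|\le1$, and put
$\chi_j:=(je+\chi)^\flat$ and $\sigma:=F_\xi(Dy)-F_\xi(Dv)$. By (V2),
\begin{equation}\label{kato}
\int Y\chi_j\,dx=\int\kappa_j\,\sigma\cdot(jDe+D\chi)\,d\mu
\ge-\int\big(|\sigma||D\chi|-j\sigma\cdot De\big)_+d\mu .
\end{equation}
Wherever $\sigma\ne0$ we have $\sigma\cdot De>0$. So the right side tends to
zero as $j\to\infty$, by dominated convergence.

For $\chi=0$, \eqref{kato} gives $r\int|\chi_j|\le\int|Z||\chi_j|$. Since
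$|\chi_j|\uparrow1_S$, it follows that
\[
r|S|\le4\int(|Z|-3r/4)_+\,dx<\infty .
\]
We may now let $j\to\infty$ in \eqref{kato} for any $\chi$. Taking the supremum
over $\chi$, we get
\begin{equation}\label{kato2}
\int_{\cO\setminus S}|Y|\,dx\le\int_SY\sgn e\,dx .
\end{equation}
On $S$ we have $Y\sgn e\le|Z|-r$. Hence \eqref{kato2} gives
\[
\|Y\|_1\le2\int_S(Y\sgn e)_+\,dx\le2\int(|Z|-r)_+\,dx .
\]
Also $Y^2\le3r|Y|+9(|Z|-r)_+^2$, as one sees by considering $|Z|\le2r$ and
$|Z|>2r$ separately. Because $r(|Z|-3r/4)_+\le4(|Z|-r/2)_+^2$, we have proved
\[
\|Y\|_2^2+r\|Y\|_1+r^2|S|\le c\,\psi_{r/2}(Z).
\]
In particular $\zeta\in L_2$. By (V1), $v\in\cD$ and $Y=Ay-Av$.

Finally, $(Y,Z)=\|Y\|_2^2+(Y,\zeta)$, where $0\le(Y,\zeta)\le r\|Y\|_1$ by
\eqref{kato2}. Together with $|Y|\ge(|Z|-r)_+$ this proves the lemma.
\qed

Now we estimate the remainder in \eqref{taylor}. Part (i) will be used for the
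Wiener processes and part (ii) for the jumps.

\begin{lemma}\label{second}
Let $u,y\in\cD$, $v:=P_r(u|0)$ and
\[
R(y,u):=\Phi_r(y|0)-\Phi_r(u|0)-(Au-Av,y-u).
\]

(i) There is a set $S\subset\cO$ such that
\[
r^2|S|\le c\,\psi_{r/2}(Au)+c\,\psi_{r/2}(Ay),\qquad
R(y,u)\le\int_S\Pi b(Dy,Du)\,dx .
\]

(ii) There is a set $S\subset\cO$ such that
\[
r^2|S|\le c\,\psi_{r/4}(Au),\qquad
R(y,u)\le c\int_S\Pi b(Dy,Du)\,dx+c\,\Phi_{r/8}(y|u).
\]
\end{lemma}

\pf (i) Let $v_1:=P_r(y|0)$ and $S:=\{u\ne v\}\cup\{y\ne v_1\}$. Lemma
\ref{first} bounds $|S|$. By \eqref{taylor},
\[
R(y,u)\le\int\big(b(Dy,Du)-b(Dv_1,Dv)\big)\,d\mu .
\]
The integrand vanishes outside $\widehat S$ by (V3), and $b\ge0$.

(ii) Let $\tilde y:=P_{r/4}(y|u)$ and $l:=\|y-\tilde y\|_1$. Then
$\tilde y\in\cD$ and $|A\tilde y-Au|\le r/4$, so that
$\psi_{r/2}(A\tilde y)\le\psi_{r/4}(Au)$. Apply (i) to $\tilde y$ and use
\eqref{tri}. This gives a set $S$ of the required size with
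\[
R(\tilde y,u)\le c\int_S\Pi b(Dy,Du)\,dx+c\,B(y,\tilde y),
\qquad B(y,\tilde y)=\Phi_{r/4}(y|u).
\]
By \eqref{dual}, the function $K:=\varphi-\Phi_r(\cdot|0)$ is given by
$K(y)=\min_{\bar v}\{\varphi(\bar v)+r\|y-\bar v\|_1\}$. Thus
$|K(y)-K(\tilde y)|\le rl$. We have
$R(y,u)=B(y,u)-K(y)+K(u)+(Av,y-u)$ and $|Av|\le r$. Therefore
\[
R(y,u)-R(\tilde y,u)\le B(y,u)-B(\tilde y,u)+2rl=\Phi_{r/4}(y|u)+\tfrac94rl .
\]
Taking $\chi=y-\tilde y$ in \eqref{dual} at level $r/8$ gives
$\Phi_{r/4}(y|u)+rl/8\le\Phi_{r/8}(y|u)$. This proves (ii).
\qed

\section{Nonlinear stochastic parabolic equations driven by L\'evy noise}\label{s3}

Let $(\Omega,\cF,\{\cF_t\},P)$ satisfy the usual conditions. Let $W^1,W^2,\dots$
be Wiener processes and $N$ a Poisson random measure on $(0,\infty)\times U$, all
independent and with increments after time $t$ jointly independent of $\cF_t$.
The intensity of $N$ is $dt\,\nu(dz)$ with $\nu$ $\sigma$-finite, and
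$\widetilde N:=N-dt\,\nu(dz)$. The jump part of the noise $\sum_kg^k\cdot dZ^k_t$
in \cite{KK} is the case $U=\mathbb N\times\bR^m$, $g(k,z)=g^k\cdot z$. We fix
$T<\infty$ and write $\Omega_T:=\Omega\times(0,T)$.

\begin{assumption}\label{assD}
The process $a$ is predictable and $\delta\le a\le\delta^{-1}$. The initial
value is $\cF_0$-measurable and $V$-valued, with
$\E(\|u_0\|_2^2+\|Du_0\|_q^q)<\infty$. The processes $f$, $h^k$ and $g(z)$ are
predictable, $f\in L_2(\Omega_T;L_2)$, the processes $h^k$ and $g(z)$ are
$V$-valued, and
\begin{equation}\label{data}
\E\int_0^T\Big(\||h|_{\ell_2}\|_2^2+\int_U\|g\|_2^2\,d\nu+\cI(t)\Big)dt<\infty,
\end{equation}
where
$\cI:=\||Dh|_{\ell_2}\|_q^q+\big(\int_U\|Dg\|_q^2\,d\nu\big)^{q/2}
+\int_U\|Dg\|_q^q\,d\nu$.
\end{assumption}

These norms are needed for the construction of the solution and do not enter the
main estimate. For $t>T$ we set $a=1$ and $f=h=g=0$.

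\begin{defn}
A solution of \eqref{spde} is an adapted c\`adl\`ag $L_2$-valued process $u$ such
that $u\in\cD$ a.e.\ on $\Omega_T$,
$\E\int_0^T(\|Au\|_2^2+\|Du\|_q^q)\,dt<\infty$, and the integral form of
\eqref{spde} holds in $L_2$ for all $t\le T$ a.s.
\end{defn}

We call $(h,g)$ \emph{simple} if only finitely many $h^k$ are nonzero, $g$
vanishes outside a set $U_0$ with $\nu(U_0)<\infty$, and $h^k$ and $g$ are
bounded in $V$ and constant in $t$ on the intervals of a finite nonrandom
partition. The next lemma is the $L_2$-theory. It follows the method of
\cite{Bz} (compare \cite{Ge}).

\begin{lemma}\label{L2}
Suppose Assumption \ref{assD} holds.

(i) Equation \eqref{spde} has a unique solution $u$.

(ii) If $(h,g)$ is simple, then $\E B(u(t),u_0)\to0$ as $t\to0$.

(iii) There are simple $(h_n,g_n)$ for which the expression \eqref{data},
evaluated at $(h_n-h,g_n-g)$, tends to zero. The solutions $u_n$ corresponding
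to $(F_n,h_n,g_n)$ satisfy $Du_n\to Du$ in $L_q(\Omega_T\times\Sigma)$ and
$A_nu_n\to Au$ weakly in $L_2(\Omega_T;L_2)$.
\end{lemma}

\pf The difference of two solutions is absolutely continuous in $L_2$, so
uniqueness follows from the monotonicity of $A$. Let $M$ be the sum of the
stochastic integrals in \eqref{spde}.

{\bf Step 1}. Let $(h,g)$ be simple. Let $J_\lambda:=(1+\lambda A)^{-1}$,
$A_\lambda:=AJ_\lambda$ and
$\varphi_\lambda(y):=\min_v\{\varphi(v)+\|y-v\|_2^2/(2\lambda)\}$. The minimum is
attained at $J_\lambda y$, and $\varphi_\lambda$ is convex with Lipschitz
gradient $A_\lambda$ (see \cite[Chapter II]{Bz}). Let $y=u^\lambda$ solve
$dy=X\,dt+dM$, $y(0)=u_0$, where $X:=f-aA_\lambda y$.

Take $(s,t]$ inside one interval of the partition, and put $m:=M(t)-M(s)$ and
$v:=J_\lambda y(s)$. We use the convexity of $\varphi_\lambda$, and then $v+m$ as
a competitor for $\varphi_\lambda(y(s)+m)$. This gives
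\[
\varphi_\lambda(y(t))\le\varphi_\lambda(y(s))+(A_\lambda y(s),m)+B(v+m,v)
+\Big(A_\lambda y(t),\int_s^tX\,dr\Big).
\]
Given $\cF_s$, the mean of $m$ is zero and the mean of $|Dm|^2$ is
$(t-s)(|Dh|_{\ell_2}^2+\int|Dg|^2d\nu)$. If $q>2$, the conditional mean of
$\|Dm\|_q^q$ is at most $C(t-s)\int\|Dg\|_q^q\,d\nu+o(t-s)$, uniformly. By
\eqref{b1} and the inequalities of H\"older and Young,
\[
\E B(v+m,v)\le C\,\E\int_s^t\big(1+\varphi_\lambda(y(s))+\cI(r)\big)dr+o(t-s).
\]
Summing over finer and finer partitions, we find
\begin{equation}\label{energy}
\E\varphi_\lambda(y(t))+\frac\delta2\,\E\int_0^t\|A_\lambda y\|_2^2\,ds
\le\E\varphi(u_0)+C\,\E\int_0^t\big(1+\varphi_\lambda(y)+\|f\|_2^2+\cI\big)ds .
\end{equation}
Here $C$ depends only on $q$, $\delta$ and a bound for $\|w\|_{q/(q-2)}$. By
Gronwall's lemma the left side is bounded uniformly in $\lambda$.

Since $y=J_\lambda y+\lambda A_\lambda y$, monotonicity gives
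\[
\frac d{dt}\|u^\lambda-u^{\lambda_1}\|_2^2\le C(\lambda+\lambda_1)
\big(\|A_\lambda u^\lambda\|_2^2+\|A_{\lambda_1}u^{\lambda_1}\|_2^2\big).
\]
Hence there is a process $u$ with $\E\sup_t\|u^\lambda-u\|_2^2\to0$. Also
$J_\lambda u^\lambda(t)\to u(t)$ in $L_2(\Omega;L_2)$, uniformly in $t$. By
maximal monotonicity, $A_\lambda u^\lambda\to Au$ weakly in $L_2(\Omega_T;L_2)$.
The bounds from \eqref{energy} pass to $u$ by lower semicontinuity. So $u$ is a
solution, and $\limsup_{t\to0}\E\varphi(u(t))\le\E\varphi(u_0)$. By (V4),
$Du(t)\to Du_0$ weakly in $L_q(\Omega\times\Sigma)$ as $t\to0$. These two facts
give (ii).

{\bf Step 2}. For general $(h,g)$, we obtain $(h_n,g_n)$ by truncating in $k$,
in $z$ and in the $V$-norm, and then approximating by step processes. By Step 1,
$\E\int_0^T(\|A_nu_n\|_2^2+\|Du_n\|_q^q)\,dt$ is bounded. By \eqref{b1},
\[
(A_nu_n-A_ju_j,u_n-u_j)\ge c^{-1}\|D(u_n-u_j)\|_q^q
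-C(n^{-1}+j^{-1})(\|Du_n\|_q+\|Du_j\|_q)^2 .
\]
It\^o's formula for $\|u_n-u_j\|_2^2$ and Davis's inequality therefore give
\[
\E\sup_{t\le T}\|u_n-u_j\|_2^2+\E\int_0^T\|D(u_n-u_j)\|_q^q\,dt\to0 .
\]
Let $u$ be the limit. By \eqref{b2}, $A_nu_n\to Au$ in $L_{q'}(\Omega_T;V^*)$.
The sequence is bounded in $L_2(\Omega_T;L_2)$, so it also converges weakly
there. Thus $u$ is a solution.
\qed

We next show that the drift does not contribute to the quadratic variation of
$Du$. This needs a proof, because the drift takes values only in $L_2$.

Let $(h,g)$ be simple and $0<\tau<1$. Given $t$, let $E_0$ be the event that $N$
has no atom in $(t,t+\tau]\times U_0$. Let $E_1$ be the event that it has exactly
one, and denote the mark of that atom by $z$. Put
\begin{gather*}
\xi^k:=\tau^{-1/2}(W^k_{t+\tau}-W^k_t),\qquad
m:=\sqrt\tau\,\xi^kh^k(t)1_{E_0}+g(t,z)1_{E_1},\\
u:=u(t),\qquad\bar u:=u(t+\tau),\qquad y:=u+m,\qquad
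\cM_\tau X:=\frac1\tau\,\E\int_0^TX(t)\,dt .
\end{gather*}
Given $\cF_t$, the $\xi^k$ are independent standard normal variables, and the
distribution of $z$ on $E_1$ is bounded by $\tau\nu$.

\begin{lemma}\label{drift}
Suppose Assumption \ref{assD} holds, $(h,g)$ is simple, and $1/w$ is locally
bounded on $\Sigma$. Then $\cM_\tau B(\bar u,y)\to0$ as $\tau\to0$.
\end{lemma}

\pf {\bf Step 1}. Let $e:=\bar u-y$, so that
\[
e=\int_t^{t+\tau}(f-aAu)\,ds+\big(M(t+\tau)-M(t)-m\big).
\]
Suppose $[t,t+\tau]$ contains no point of the partition. Then the last bracket
is of size $\tau$ on $E_0$, of size $\sqrt\tau$ on $E_1$, which has probability
$O(\tau)$, and of size one on the remaining event, which has probability
$O(\tau^2)$. So its second moment in $L_2$ is $O(\tau^2)$. The other $t$ form a
set of measure $O(\tau)$, on which this moment is $O(\tau)$. Hence
\begin{equation}\label{small}
\E\int_0^T\|e\|_2^2\,dt\le C\tau^2 .
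\end{equation}

Put $\sigma:=F_\xi(Dy)-F_\xi(Du)$. Then
\begin{equation}\label{split}
B(\bar u,y)\le\<A\bar u-Ay,e\>=(A\bar u-Au,e)-\int\sigma\cdot De\,d\mu .
\end{equation}
By \eqref{small} and the continuity of time translations in $L_2$, we have
$\cM_\tau(A\bar u-Au,e)\to0$. Next, \eqref{b2} with $\eta=Dy$, together with
\eqref{b1} and Young's inequality, gives
\[
|\sigma||De|\le\tfrac12b(D\bar u,Dy)+c\,b(Dy,Du).
\]
By \eqref{b1}, $\cM_\tau B(y,u)\le C$. Thus \eqref{split} shows that
$\cM_\tau B(\bar u,y)\le C$. Write $\rho=\rho(Du)$. Since
$\rho\le c\rho(Dy)+c|Dm|^{q-2}$, we conclude that
\begin{equation}\label{bounded}
\cM_\tau\int\big(\rho|De|^2+|De|^q\big)\,d\mu\le C .
\end{equation}
It remains to prove that $\cM_\tau\int\sigma\cdot De\,d\mu\to0$. Note that
$\sigma=0$ outside $E_0\cup E_1$.

{\bf Step 2}. On $E_0$ write $\sigma=\sqrt\tau\,\xi^k\Theta^k+\sigma_1+\sigma_2$,
where
\[
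\Theta^k:=F_{\xi\xi}(Du)Dh^k,\qquad
\sigma_2:=\sigma1_{\{|Dm|^{q-2}>\rho\}}.
\]
If $q=2$, then $\sigma_2=0$. If $q>2$, then $|\sigma_2|^{q'}\le c|Dm|^q$, so
$\cM_\tau(1_{E_0}\|\sigma_2\|_{q'}^{q'})\le C\tau^{q/2-1}$. For fixed values of
the $\xi^k$ we have $\tau^{-1/2}\sigma_1\to0$ pointwise and
$\tau^{-1/2}|\sigma_1|\le c\rho|\xi^kDh^k|$. By dominated convergence,
$\cM_\tau(1_{E_0}\int|\sigma_1|^2\rho^{-1}d\mu)\to0$. By \eqref{bounded} and
H\"older's inequality, the contributions of $\sigma_1$ and $\sigma_2$ tend to
zero.

The function $\Theta^k$ lies in $L_2(\Omega_T\times\Sigma)$ with the weight
$\rho^{-1}\le1/w$. This weight is locally bounded. So $\Theta^k$ can be
approximated within any $\eps>0$, in that space, by a predictable process
$\Theta_\eps^k$ that takes finitely many values in $C_0^\infty(\Sigma)$. By
\eqref{bounded}, (V4) and \eqref{small},
\[
\Big|\cM_\tau\Big(1_{E_0}\sqrt\tau\,\xi^k\int\Theta^k\cdot De\,d\mu\Big)\Big|
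\le C\eps+C(\eps)\cM_\tau(\sqrt\tau\,|\xi|\,\|e\|_2)
\le C\eps+C(\eps)\sqrt\tau .
\]
Here $\xi$ is the finite vector of those $\xi^k$ for which $h^k\not\equiv0$.

{\bf Step 3}. On $E_1$ we have $\sigma=F_\xi(Du+Dg(t,z))-F_\xi(Du)$. This is a
fixed element of $L_{q'}(\Omega_T\times U_0\times\Sigma)$, evaluated at the mark
$z$. Approximate it within $\eps$ in that space, as in Step 2. Then
\[
\Big|\cM_\tau\Big(1_{E_1}\int\sigma\cdot De\,d\mu\Big)\Big|
\le C\eps+C(\eps)\cM_\tau(1_{E_1}\|e\|_2)\le C\eps+C(\eps)\sqrt\tau .
\]
Letting $\tau\to0$ and then $\eps\to0$ finishes the proof.
\qed

The noise coefficients will be measured by the energy densities
\[
\Gamma(u,h):=\Pi\big(\rho(Du)|Dh|_{\ell_2}^2\big),\qquad
\Gamma^\sharp(u,g):=\Pi\big(\rho(Du)|Dg|^2+|Dg|^q\big).
\]
We can now state the main theorem.

\begin{thm}\label{main}
Suppose Assumptions \ref{assF} and \ref{assD} hold, and let $p\in(2,\infty)$.
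Then \eqref{spde} has a unique solution $u$, and
\begin{align}
\E\int_0^T\|Au\|_p^p\,dt\le{}&c\,\E[u_0|0]_p^p
+c\,\E\int_0^T\Big(\|f\|_p^p+\|\Gamma(u,h)\|_{p/2}^{p/2}\Big)dt\nonumber\\
&+c\,\E\int_0^T\Big\{\Big(\int_U\|\Gamma^\sharp(u,g)\|_{p/2}\,d\nu\Big)^{p/2}
+\int_U[u+g|u]_p^p\,d\nu\Big\}dt,\label{est}
\end{align}
where $c=c(p,q,\delta)$ is independent of $d$, $\alpha$, $w$, $\cO$, $\nu$ and
$T$.
\end{thm}

\pf By Lemma \ref{L2} only \eqref{est} has to be proved, and we may assume that
its right side is finite. For $s,\lambda\ge0$ let
$\Lambda(s,\lambda):=s\,(1\wedge(s/\lambda))^p$, with $\Lambda(s,0):=s$. This
function is $(p+1)$-Lipschitz in $s$ and satisfies
$s1_{s>\lambda}\le\Lambda(s,\lambda)\le s$. By scaling,
\begin{equation}\label{layer}
\int_0^\infty r^{p-3}(s-r)_+^2\,dr=c_1s^p,\qquad
\int_0^\infty r^{p-3}\Lambda(s,\lambda r^2)\,dr=c_2\lambda^{1-p/2}s^{p/2}
\quad(\lambda>0),
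\end{equation}
where $c_1,c_2\in(0,\infty)$ depend only on $p$.

Let $\theta\in(0,1]$, and let $\pi(\omega,t,z)\ge0$ be predictable with
$\int_U\pi\,d\nu\le1$. Both will be chosen later. Put
$\Psi(r):=\E\int_0^T\psi_r(Au)\,dt$ and, with $\lambda:=\theta^2r^2$,
\begin{align*}
Q(r):={}&\E\Phi_r(u_0|0)+\E\int_0^T\!\!\int_\cO
\big(\Lambda(f^2,\lambda)+\Lambda(\Gamma(u,h),\lambda)\big)\,dx\,dt\\
&+\E\int_0^T\!\!\int_U\Big(\int_\cO\Lambda(\Gamma^\sharp(u,g),\lambda\pi)\,dx
+\Phi_{r/8}(u+g|u)\Big)d\nu\,dt .
\end{align*}

{\bf Step 1}. In Steps 1 and 2 we work under the hypotheses of Lemma
\ref{drift}, and we prove
\begin{equation}\label{level}
\Psi(r)\le c_0\theta\,\Psi(r/4)+c_0Q(r),\qquad c_0=c_0(p,q,\delta)\ge1 .
\end{equation}
Fix $r$, and let $Y:=Au-AP_r(u|0)$. This process is adapted, and
$\|Y\|_2\le\|Au\|_2$ by Lemma \ref{first}. Apply $\cM_\tau$ to the identity
\[
\Phi_r(\bar u|0)-\Phi_r(u|0)=(Y,\bar u-u)+R(\bar u,u).
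\]
By \eqref{quasi} and Lemma \ref{L2}(ii), the left side gives at least
\[
-\frac1\tau\int_0^\tau\E\Phi_r(u(t)|0)\,dt\ge-c\,\E\Phi_r(u_0|0)-o(1).
\]
The increment of $M$ is orthogonal to $Y(t)$. Therefore
$\cM_\tau(Y,\bar u-u)\to\E\int_0^T(Y,f-aAu)\,dt$. By Lemma \ref{first},
\begin{align*}
(Y,aAu-f)&\ge\delta\|Y\|_2^2-\theta r\|Y\|_1-\int_{|f|>\theta r}|Y||f|\,dx\\
&\ge\frac\delta2\psi_r(Au)-c\,\theta\psi_{r/2}(Au)
-c\int_\cO\Lambda(f^2,\lambda)\,dx .
\end{align*}
Consequently,
\begin{equation}\label{step1}
\Psi(r)\le c\,\theta\Psi(r/2)+c\,Q(r)+\frac2\delta\limsup_{\tau\to0}\cM_\tau R(\bar u,u).
\end{equation}

{\bf Step 2}. We estimate $R(\bar u,u)$ on three events.

On $E_0$ put $\gamma:=\Pi(\rho(Du)|\xi^kDh^k|^2)$, and take $S$ from Lemma
\ref{second}(i). We have
$\int_S\gamma\,dx\le\int_\cO(\gamma-\lambda)_+dx+\lambda|S|$. Hence \eqref{tri}
and \eqref{b1} give
\begin{align*}
R(\bar u,u)\le{}&c\,B(\bar u,y)+c\,1_{q>2}\,\tau^{q/2}\|\xi^kDh^k\|_q^q\\
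&+c\,\tau\int_\cO(\gamma-\lambda)_+\,dx
+c\,\tau\theta^2\big(\psi_{r/2}(Au)+\psi_{r/2}(A\bar u)\big).
\end{align*}
Given $\cF_t$, the mean of $\gamma$ is $\Gamma(u,h)$. By Minkowski's inequality
its moment of order $p+1$ is at most $c\,\Gamma(u,h)^{p+1}$. Since
$(\gamma-\lambda)_+\le\gamma\wedge(\gamma^{p+1}\lambda^{-p})$, we get
\[
\E\big[(\gamma-\lambda)_+\,\big|\,\cF_t\big]\le c\,\Lambda(\Gamma(u,h),\lambda).
\]

On $E_1$ take $S$ from Lemma \ref{second}(ii), and split the integral over $S$
at the level $\lambda\pi(t,z)$. By \eqref{b1}, \eqref{tri} and \eqref{quasi},
\[
R(\bar u,u)\le c\,B(\bar u,y)
+c\int_\cO\Lambda(\Gamma^\sharp(u,g),\lambda\pi)\,dx
+c\,\theta^2\pi\,\psi_{r/4}(Au)+c\,\Phi_{r/8}(u+g|u).
\]
The last three terms are $\cF_t$-measurable functions evaluated at the mark $z$.
So their conditional mean on $E_1$ is at most $\tau$ times their integral with
respect to $\nu$.

Outside $E_0\cup E_1$ we have $y=u$, and $R(\bar u,u)\le2B(\bar u,y)$ by Lemma
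\ref{second}(i).

Adding the three bounds and using Lemma \ref{drift}, we obtain
\[
\limsup_{\tau\to0}\cM_\tau R(\bar u,u)\le c\,\theta^2\Psi(r/4)+c\,Q(r).
\]
With \eqref{step1} this proves \eqref{level}. Now fix $\theta:=4^{-p}/c_0$. The
function $\Psi$ is bounded, because $Au\in L_2(\Omega_T;L_2)$. So iteration of
\eqref{level} gives
\begin{equation}\label{iter}
\Psi(r)\le c_0\sum_{j=0}^\infty4^{-jp}Q(4^{-j}r).
\end{equation}

{\bf Step 3}. We remove the hypotheses of Lemma \ref{drift}. They hold for the
approximations in Lemma \ref{L2}(iii). Thus \eqref{iter} holds for $\Psi_n$ and
$Q_n$, with the same $c_0$, $\theta$ and $\pi$. By convexity and weak
convergence, $\Psi(r)\le\liminf\Psi_n(r)$.

By H\"older's inequality, $\rho_n(Du_n)|Dh_n|^2_{\ell_2}$ converges to
$\rho(Du)|Dh|_{\ell_2}^2$ in $L_1(\Omega_T\times\Sigma)$. In the same way,
\[
\rho_n(Du_n)|Dg_n|^2+|Dg_n|^q\to\rho(Du)|Dg|^2+|Dg|^q
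\quad\text{in }L_1(\Omega_T\times U\times\Sigma).
\]
So the terms of $Q_n$ that contain $\Lambda$ converge.

Along a subsequence, $\Phi^n_{r/8}(u_n+g_n|u_n)$ converges to $\Phi_{r/8}(u+g|u)$
a.e., by Remark \ref{cont}. By \eqref{quasi} and \eqref{b1} it is dominated by
$c\int(\rho_n(Du_n)|Dg_n|^2+|Dg_n|^q)\,d\mu$, which converges in
$L_1(\Omega_T\times U)$. Hence its integral converges. The initial term is
treated in the same way. Thus $Q_n(r)\to Q(r)$ for each $r$, with a bound
independent of $n$ and $r$. This proves \eqref{iter} in general.

{\bf Step 4}. Multiply \eqref{iter} by $r^{p-3}$ and integrate. By
\eqref{layer},
\[
c_1\E\int_0^T\|Au\|_p^p\,dt
\le c_0\sum_{j=0}^\infty4^{-2j}\int_0^\infty r^{p-3}Q(r)\,dr .
\]
Choose
$\pi:=\|\Gamma^\sharp(u,g)\|_{p/2}\big/\int_U\|\Gamma^\sharp(u,g)\|_{p/2}\,d\nu$,
where $0/0:=0$ and $u$ is replaced by its left limit. Then
\[
\int_{\{\pi>0\}}\pi^{1-p/2}\|\Gamma^\sharp(u,g)\|_{p/2}^{p/2}\,d\nu
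=\Big(\int_U\|\Gamma^\sharp(u,g)\|_{p/2}\,d\nu\Big)^{p/2}.
\]
By \eqref{layer} and the definition of $[\,\cdot\,|\,\cdot\,]_p$, the integral of
$r^{p-3}Q(r)$ is therefore bounded by the right side of \eqref{est}.
\qed

\begin{remark}\rm
(i) If $q>2$, the noise terms in \eqref{est} contain $Du$, as they already do in
the $L_2$-theory. Suppose $w=0$ and $\Pi(|Dh|^q_{\ell_2})$ is bounded. Then
H\"older's inequality gives $\Gamma(u,h)^{q/(q-2)}\le C\,\Pi(|Du|^q)$. So the
Wiener term is finite for $p=2q/(q-2)$, whatever $F$ and $\cO$ are. Theorem
\ref{holder} shows how elliptic estimates give all $p$.

(ii) In the first jump term the $\nu$-integral is outside the norm. For
infinitely many L\'evy processes this asks more of $g$ than the linear theory in
\cite{KK} does. The singular range $1<q<2$ is not treated here.
\end{remark}

\section{Applications}\label{s4}

We first explain the terms $[u_0|0]_p$ and $[u+g|u]_p$. Suppose that a state $u$
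is held at rest by the force $Au$ and is then moved to $y_0$. The following
lemma shows that $[y_0|u]_p$ is no larger, up to a constant, than the $L_p$-norm
of the resulting drift. In particular, taking $u=0$, the condition
$[u_0|0]_p<\infty$ is necessary for a bound on $Au$ that is uniform in $T$.

\begin{lemma}\label{relax}
Let $u\in\cD$ and $y_0\in V$, and let $y$ solve $y_t=Au-Ay$, $y(0)=y_0$. Then
\[
[y_0|u]_p^p\le c\int_0^\infty\|Ay(t)-Au\|_p^p\,dt .
\]
\end{lemma}

\pf Put $Z:=Ay-Au$ and $Y:=Ay-AP_r(y|u)$, and let a bar denote evaluation at
$t+\tau$. By \eqref{taylor},
\[
\Phi_r(y|u)-\Phi_r(\bar y|u)\le(\bar Y,y-\bar y)+B(y,\bar y)
\le(\bar Y,y-\bar y)+(\bar Z-Z,\bar y-y).
\]
Divide by $\tau$, integrate over $(0,T)$ and let $\tau\to0$. Using Lemma
\ref{L2}(ii), Remark \ref{cont}, \eqref{quasi} and Lemma \ref{first}, we get for
almost every $T$
\[
\Phi_r(y_0|u)\le B(y(T),u)+\int_0^T(Y,Z)\,dt
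\le B(y(T),u)+c\int_0^\infty\psi_{r/2}(Z)\,dt .
\]
Since $\int_0^\infty B(y,u)\,dt\le\int_0^\infty(Z,y-u)\,dt\le\|y_0-u\|_2^2/2$, the
term $B(y(T),u)$ tends to zero along a sequence of such $T$. Now integrate in
$r$ and use \eqref{layer}.
\qed

For $q=2$ we obtain estimates whose right side does not involve $u$. Let
$H^\sigma_p=H_p^\sigma(\bR^d)$ be the space of Bessel potentials.

\begin{thm}\label{quadratic}
Suppose Assumptions \ref{assF} and \ref{assD} hold with $q=2$ and $w=0$, and let
$u$ be the solution of \eqref{spde}.

(i) If $u_0=g=0$, then for every $\alpha\in(0,2]$ and every open set $\cO$,
\[
\E\int_0^T\|Au\|_p^p\,dt\le C(d,\alpha,p,\delta)\,
\E\int_0^T\Big(\|f\|_p^p+\|h\|_{H_p^{\alpha/2}(\ell_2)}^p\Big)dt .
\]

(ii) Let $\cO=\bR^d$. Assume either that $\alpha<1$ and $\sigma>\alpha-\alpha/p$,
or that $A=-\Delta^{\alpha/2}$ and $\sigma=\alpha-\alpha/p$. Then the same
estimate holds for general $u_0$ and $g$ if one adds to its right side
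\[
C(d,\alpha,p,\delta,\sigma)\,\E\Big[\|u_0\|_{H_p^\sigma}^p
+\int_0^T\Big\{\Big(\int_U\|g\|_{H_p^{\alpha/2}}^2d\nu\Big)^{p/2}
+\int_U\|g\|_{H_p^\sigma}^pd\nu\Big\}dt\Big].
\]
\end{thm}

\begin{remark}\rm
The condition $\sigma>\alpha-\alpha/p$ is the condition
$\eps_1>\alpha(1/2-1/p)$ of \cite{KK}, with $\sigma=\alpha/2+\eps_1$. So for
$\alpha<1$ and finitely many L\'evy processes, the bound of \cite{KK} for
$\Delta^{\alpha/2}u$ in $L_p$ holds for every operator \eqref{ex1}. The second
case of (ii) is known (see \cite{MP}). It is included to show that Theorem
\ref{main} loses no derivatives.
\end{remark}

\pf For $\alpha<2$ and $p\ge2$, Stein's inequality \cite{St} states that
\[
\big\|\big(\Pi|Dv|^2\big)^{1/2}\big\|_{L_p(\bR^d)}\le C\|v\|_{H_p^{\alpha/2}} .
\]
For $\alpha=2$ this is classical. It extends to $\ell_2$-valued $v$: apply it to
$\xi^kv^k$ with independent standard normal $\xi^k$, and average. This bounds
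the terms with $\Gamma$ and $\Gamma^\sharp$ in \eqref{est}, and proves (i).

For (ii) it remains to show that $[u+g|u]_p\le C\|g\|_{H_p^\sigma}$ for $u\in\cD$
and $g\in V$. If $A=-\Delta^{\alpha/2}$, then Lemma \ref{relax} and the semigroup
description of Besov spaces (see \cite{Tr}) give
\[
[u+g|u]_p^p\le c\int_0^\infty\|Ae^{-tA}g\|_p^p\,dt
\le C\|g\|_{B_{p,p}^{\alpha-\alpha/p}}^p\le C\|g\|_{H_p^{\alpha-\alpha/p}}^p .
\]

Now let $\alpha<1$. Choose $\beta\in(\alpha,1)$ with $\alpha+\beta(p-2)<\sigma p$.
For $\chi\in V\cap C^\beta(\bR^d)$ and $v\in V\cap L_1$, \eqref{b2} gives
\[
|\<A(u+\chi)-Au,v\>|\le c\iint
\frac{|\chi(x)-\chi(y)|\,(|v(x)|+|v(y)|)}{|x-y|^{d+\alpha}}\,dx\,dy
\le C\|\chi\|_{C^\beta}\|v\|_1 .
\]
Let $g_j$, $j\ge0$, be the Littlewood--Paley blocks of $g$. Write
$g=\sum_j\phi_j*g_j$, where the $\phi_j$ are the usual kernels with slightly
larger Fourier supports. Put
\[
\chi:=\sum_j\phi_j*\big(g_j1_{\{|g_j|\le\kappa r2^{-j\beta}\}}\big).
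\]
Then $\chi\in V$ and $\|\chi\|_{C^\beta}\le C\kappa r$. So $u+\chi\in\cC_r(u)$ if
the constant $\kappa$ is small. By almost orthogonality,
\[
\Phi_r(u+g|u)\le c\|D(g-\chi)\|_2^2
\le C\sum_j2^{j\alpha}\int g_j^2\,1_{\{|g_j|>\kappa r2^{-j\beta}\}}\,dx .
\]
Integration in $r$ gives
$[u+g|u]_p^p\le C\sum_j2^{j(\alpha+\beta(p-2))}\|g_j\|_p^p\le C\|g\|_{H_p^\sigma}^p$.
\qed

Our last application concerns the stochastic $q$-Laplace equation with
multiplicative noise,
\begin{equation}\label{qlap}
du=\big(a(\omega,t)\Delta_qu+f(u)\big)\,dt+\sum_{k=1}^\infty h^k(u)\,dW^k_t,
\qquad u|_{\partial\cO}=0,\quad u(0)=u_0,
\end{equation}
where $f(u)=f(\omega,t,x,u(x))$ and $h^k(u)=h^k(\omega,t,x,u(x))$.

\begin{assumption}\label{assQ}
The set $\cO$ is a bounded smooth domain, $q>2$, and $a$ is as in Assumption
\ref{assD}. The functions $f$ and $h$ are predictable. Uniformly in the other
variables, $f$ is Lipschitz in $u$, $f(\omega,t,x,0)$ is bounded, and $h$ is
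Lipschitz in $(x,u)\in\overline\cO\times\bR$ with values in $\ell_2$. Finally,
$h(\omega,t,x,0)=0$ for $x\in\partial\cO$.
\end{assumption}

For $\cF_0$-measurable $u_0\in L_2(\Omega;L_2)$, equation \eqref{qlap} has a
unique variational solution
$u\in L_2(\Omega;C([0,T];L_2))\cap L_q(\Omega_T;W_0^{1,q}(\cO))$; see \cite{KR}.

We need two elliptic estimates. If $v\in W_0^{1,q}(\cO)$ and $\Delta_qv=\Div G$,
then $\|\nabla v\|_{(q-1)s}^{q-1}\le C\|G\|_s$ for $q'\le s<\infty$ (see
\cite{KZ}). There is also $\gamma=\gamma(d,q,\cO)\in(0,1)$ such that
$\|v\|_{C^{1+\gamma}(\overline\cO)}^{q-1}\le C\|G\|_{C^{1/2}(\overline\cO)}$ (see
\cite{Li,BCDS}). Taking for $G$ the gradient of the Newtonian potential of
$\Delta_qv$, we obtain
\begin{equation}\label{ell}
\|\nabla v\|_{(q-1)s}^{q-1}\le C\|\Delta_qv\|_s\quad(2\le s<\infty),\qquad
\|v\|_{C^{1+\gamma}(\overline\cO)}^{q-1}\le C\|\Delta_qv\|_{2d}.
\end{equation}

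\begin{thm}\label{holder}
Suppose Assumption \ref{assQ} holds. There is $\beta=\beta(d,q,\cO)>0$ such that,
for every $\cF_0$-measurable $u_0\in L_2(\Omega;L_2)$, every $t_0\in(0,T)$ and
every $p<\infty$, the solution of \eqref{qlap} satisfies
\[
\E\int_{t_0}^T\|\Delta_qu\|_p^p\,dt
+\E\|\nabla u\|_{C^\beta([t_0,T]\times\overline\cO)}^p<\infty .
\]
\end{thm}

\pf Here $A=-\Delta_q$ and $V=W_0^{1,q}(\cO)$. Call an exponent $s\ge2$
\emph{good} if $\E\int_{t_0}^T\|Au\|_s^s\,dt<\infty$ for every $t_0>0$.

{\bf Step 1}. By Assumption \ref{assQ}, $h^k(u)\in V$ and
\[
|f(u)|+|h(u)|_{\ell_2}\le C(1+|u|),\qquad
|\nabla(h(u))|_{\ell_2}\le C(1+|\nabla u|).
\]
Also $\E\|\nabla u(t_1)\|_q^q<\infty$ for almost every $t_1$. So Assumption
\ref{assD} holds on $[t_1,T]$ for the data $u(t_1)$, $f(u)$ and $h(u)$. The
solution given by Lemma \ref{L2} for these data is a variational solution, and
by uniqueness it equals $u$. Thus $2$ is good, and Theorem \ref{main} applies to
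$u$ on $[t_1,T]$.

{\bf Step 2}. Let $s$ be good. We show that $p:=s+2-q'$ is good. Since $s\ge q'$,
we have $qp/2\le(q-1)s$. We also have $\Gamma(u,h(u))\le C(1+|\nabla u|^q)$. By
\eqref{ell} and Poincar\'e's inequality, the terms with $f$ and $\Gamma$ in
\eqref{est} are therefore finite on $[t_1,T]$.

For the initial term, let $y\in\cD$ and $v:=P_r(y|0)$. By Lemma \ref{proj},
Poincar\'e's inequality and \eqref{b1},
\[
B(y,v)\le\<Ay-Av,y-v\>\le\int(|Ay|-r)_+|y-v|\,dx
\le C\|(|Ay|-r)_+\|_{q'}\,B(y,v)^{1/q}.
\]
Hence $\Phi_r(y|0)\le C\int(|Ay|-r)_+^{q'}dx$, and so
$[y|0]_p^p\le C\|Ay\|_s^s$. It follows that $\E[u(t_1)|0]_p^p<\infty$ for almost
every $t_1$. By Theorem \ref{main}, $p$ is good. Since $2-q'>0$ and $\cO$ is
bounded, every exponent is good.

{\bf Step 3}. By \eqref{ell}, the process $L(t):=\|u(t)\|_{C^{1+\gamma}}$ lies in
$L_p(\Omega\times(t_0,T))$ for all $p$. The equation and the
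Burkholder--Davis--Gundy inequality give
$\E\|u(t)-u(s)\|_2^p\le C|t-s|^{p/2-1}$ on $[t_0,T]$. By Kolmogorov's theorem,
the seminorm $L_0$ of $u$ in $C^{1/3}([t_0,T];L_2)$ has all moments.
Interpolation, with $\kappa:=\gamma/(2+2\gamma+d)$, gives
\[
\|u(t)-u(s)\|_{C^{1+\gamma/2}}
\le C\,(L(t)+L(s))^{1-\kappa}L_0^\kappa\,|t-s|^{\kappa/3}.
\]
Hence $u\in L_p(\Omega;W^{\kappa/4,p}(t_0,T;C^{1+\gamma/2}(\overline\cO)))$ for
all $p$. For $p>20/\kappa$ this Sobolev space in time embeds into
$C^{\kappa/5}([t_0,T];C^{1+\gamma/2}(\overline\cO))$. The continuous
representative is $u$ itself, because $u$ is continuous in $L_2$. The theorem
follows with $\beta=\kappa/5$.
\qed

\end{document}
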